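\documentclass[leqno]{amsart}
\usepackage{times}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\T{{\mathbb T}}
\def\Sp{{\mathbb S}}
\def\le{\leqslant}
\def\ge{\geqslant}
\def\d{{\partial}}
\def\eps{\varepsilon}
\def\om{\omega}
\def\si{{\sigma}}
\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\IM}{Im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\numberwithin{equation}{section}

\begin{document}

\title[Critical dimension for finite time extinction]{The critical dimension for finite time extinction in damped Schr\"odinger equations on compact manifolds}
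\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Schr\"odinger equation with sublinear damping on a compact manifold without boundary. We prove that all finite energy solutions vanish in finite time, whatever the metric, if and only if the dimension is at most four. For $H^2$ solutions, the critical dimension is eight. Up to dimension four, extinction persists for solutions of bounded energy when energy-subcritical power nonlinearities are added, with no smallness assumption. The proofs rely on two linear results: a power gain, on every manifold, over the $L^1$ lower bound given by Strichartz estimates, and the construction of metrics on which a wave packet travels for a long time without dispersing.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

Carles and Gallo \cite{CaGa11} introduced the equation
\begin{equation}\label{eq:main}
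i\d_t u+\frac12\Delta u=-ib\frac{u}{|u|^\alpha},\quad t\ge0,\ x\in M;\qquad u_{\mid t=0}=u_0,
\end{equation}
on a compact manifold $M$ of dimension $d$. They showed that $u$ vanishes identically after a finite time if $u_0\in H^1$ and $d=1$, or if $u_0\in H^2$ and $d\le3$. They asked whether this remains true in several dimensions in the presence of a power nonlinearity. Carles and Ozawa \cite{CaOz15} studied
\begin{equation}\label{eq:full}
i\d_t u+\frac12\Delta u=V(x)u+\lambda|u|^{2\si_1}u-ia|u|^{2\si_2}u-ib\frac{u}{|u|^\alpha},
\end{equation}
and obtained extinction for $d=1$, as well as for $d=2$ when $1/2\le\si_1\le3/2$ and the datum lies in $H^2$ and has small mass. B\'egout and D\'iaz treated Euclidean domains, complex coefficients and source terms \cite{Be20,BeDi20,BeDi22,BeDi23}; a summary is given in \cite{BeDi24}. In these works the mass identity is combined with an inequality of Nash type and a bound in $H^s$, $s=1$ or $2$, an argument which requires $d<2s$. The restriction disappears for the parabolic Ginzburg--Landau equation \cite{BeDi26}.

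The purpose of this paper is to decide in which dimensions finite time extinction is a general property of \eqref{eq:main}. For $s=1$ and $s=2$, we show that:
\begin{itemize}
\item If $d\le 4s$, every $H^s$ solution vanishes in finite time, for every metric.
\item If $d>4s$, every compact manifold carries a metric for which generic $H^s$ solutions never vanish.
\item For $s=1$, the first conclusion extends to large solutions of \eqref{eq:full}.
\end{itemize}

\begin{assumption}\label{hyp:main}
The manifold $M$ is smooth, compact, connected, without boundary, of dimension $d\ge1$. All metrics are smooth. We have $b>0$ and $0<\alpha\le1$, and we set $p=2-\alpha$.
\end{assumption}

\begin{definition}\label{def:sol}
A solution to \eqref{eq:main} is a function $u\in C(\R_+;L^2(M))$ which satisfies the equation in the sense of distributions, with $u/|u|^\alpha$ understood as a measurable function $G$ such that $G=u/|u|^\alpha$ where $u\ne0$. Where $u=0$, we require $G=0$ if $\alpha<1$, and $|G|\le1$ if $\alpha=1$. A weak solution to \eqref{eq:full} is defined in the same way, with the additional requirement $u\in L^\infty(\R_+;H^1(M))$.
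\end{definition}

For each $u_0\in L^2(M)$, \eqref{eq:main} has a unique solution (see Section~\ref{sec:flow}).

\begin{theorem}\label{theo:main}
(1) There exists $\eps=\eps(d,\alpha)>0$ such that the following holds whenever $\frac d4-\eps<s\le2$. For every metric on $M$ and every $u_0\in H^s(M)$, there exists $T>0$ such that the solution to \eqref{eq:main} satisfies $u(t)=0$ for $t\ge T$. The time $T$ is bounded on bounded subsets of $H^s(M)$.\\
(2) Suppose that $d\ge3$ or $M=\T^2$, and let $0\le s<\frac d4-\frac16$. There exist a metric on $M$, independent of $\alpha$ and $b$, and $\kappa>0$, such that for all $u_0$ in a dense $G_\delta$ subset of $H^s(M)$,
\begin{equation*}
\limsup_{t\to\infty}\,t^\kappa\|u(t)\|_{L^2}=\infty .
\end{equation*}
\end{theorem}

Since $\frac54-\frac16>1$ and $\frac94-\frac16>2$, we obtain a complete answer for $H^1$ and $H^2$ data.

\begin{corollary}\label{cor:dim}
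Finite time extinction holds in \eqref{eq:main} for all metrics on $M$ and all $u_0\in H^1(M)$ if and only if $d\le4$. It holds for all metrics on $M$ and all $u_0\in H^2(M)$ if and only if $d\le8$.
\end{corollary}

\begin{theorem}\label{theo:full}
Let $d\le4$, $V\in L^\infty(M;\R)$, $\lambda\in\R$, $a\ge0$, and $\si_1,\si_2>0$ with $(d-2)\si_j<2$. For every metric on $M$, every weak solution to \eqref{eq:full} vanishes in finite time.
\end{theorem}

In particular, when $M$ is compact and $\alpha>0$, all the solutions constructed in \cite{CaOz15} vanish in finite time. The smallness assumption, the $H^2$ regularity and the restriction $1/2\le\si_1\le3/2$ are not needed.

Let us explain the numerology. A function of norm $m\ll1$ in $L^2$, bounded in $H^s$, lives at frequencies at most $k\approx m^{-1/s}$. If it occupies a volume $v$, its amplitude is $mv^{-1/2}$, and the damping acts on the time scale $(mv^{-1/2})^\alpha$. So the question is whether a free wave of frequency $k$ can remain in a volume much smaller than $k^{-2s}$. For a normalized wave, the square root of this volume is measured by the $L^1$ norm. We write $U(t)=e^{it\Delta/2}$, and $E_k$ for the range of the projector $\mathbf 1_{[0,k^2]}(-\Delta)$.

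\begin{theorem}\label{theo:linear}
(1) There exists $\eps=\eps(d)>0$ such that, for every metric on $M$ and all large $k$,
\begin{equation*}
\int_0^1\|U(t)f\|_{L^1}dt\ge k^{-\frac d4+\eps}\|f\|_{L^2},\quad\forall f\in E_k.
\end{equation*}
(2) Suppose that $d\ge3$ or $M=\T^2$, and let $\eta>0$. There exist a metric on $M$ and, for arbitrarily large $k$, a function $f_k\in E_{2k}$ with $\|f_k\|_{L^2}=1$, such that
\begin{equation*}
\sup_{|t|\le k}\|U(t)f_k\|_{L^1}\le k^{-\frac d4+\frac16+\eta}.
\end{equation*}
\end{theorem}

The Strichartz estimates of Burq, G\'erard and Tzvetkov \cite{BGT} give the lower bound $k^{-d/4}$, which just misses the case $d=4s$. In the other direction, the Gaussian beams on the sphere have $L^1$ norm of order $k^{-(d-1)/4}$, which just misses the case $d=4s+1$. By a result of Sogge and Zelditch \cite{SoZe11}, no eigenfunction on any manifold does better. Each side of Corollary~\ref{cor:dim} thus requires going beyond one of these two exponents.

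To prove the lower bound, we show that a wave which nearly saturates $k^{-d/4}$ contains a coherent state, and we follow this state up to a stopping time at which it has spread. To prove the upper bound, we tune a metric with many degenerate closed geodesics so that nearly $k^{1/3}$ quasimodes, of consecutive angular momenta in an arithmetic progression, have equally spaced eigenvalues. Their superposition rotates rigidly. The principle is that of dispersion compensation by resonant cavities in optics \cite{GiTo64}.

\begin{remark}
For fractional $s\le2$, the range $\frac d4-\frac16\le s\le\frac d4-\eps$ is left open. Theorem~\ref{theo:full} applies to any weak solution; we do not discuss existence or uniqueness for \eqref{eq:full} when $d=3,4$.
\end{remark}

\section{Cauchy problem and preliminary estimates}\label{sec:prelim}

\subsection{Linear tools}
We write $(f\mid g)=\int_Mf\bar g$. Fix $\chi\in C_c^\infty((-1,1);[0,1])$ equal to $1$ on $[-1/4,1/4]$, and set $\Pi_\ell=\chi(-\ell^2\Delta)$ for $0<\ell\le1$. The next lemma gathers results from \cite[\S2--3]{BGT}. The second point is the WKB construction of that paper followed by stationary phase, and the third one uses \cite{KeTa98}.

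\begin{lemma}\label{lem:BGT}
(1) If $\phi$ stays in a bounded subset of $C_c^\infty(\R)$, then $\phi(-\ell^2\Delta)$ is bounded on $L^r(M)$, $1\le r\le\infty$, uniformly in $0<\ell\le1$. Its norm from $L^1$ to $L^2$ is $O(\ell^{-d/2})$.\\
(2) Let $\tau_0>0$ be small. For $\tau_0/4\le\tau\le2\tau_0$, the kernel of $U(h\tau)\Pi_{h/2}$ is
\begin{equation}\label{eq:kernel}
h^{-d/2}\,\mathfrak a_h(\tau,x,y)\,e^{i\varphi(\tau,x,y)/h}+O(h^\infty),\qquad\varphi=\frac{\dist(x,y)^2}{2\tau},
\end{equation}
where $\mathfrak a_h$ is bounded in $C^\infty$ and supported in $\dist(x,y)\le C\tau_0$.\\
(3) Let $d\ge3$, $2^*=\frac{2d}{d-2}$, $2_*=\frac{2d}{d+2}$, $N\ge1$. If $v$ takes its values in $E_{2N}$ and $\d_tv-\frac i2\Delta v=F_1+F_2$ on an interval $J$ with $|J|\le1/N$, then
\begin{equation*}
\|v\|_{L^\infty(J;L^2)\cap L^2(J;L^{2^*})}\lesssim\|v(\inf J)\|_{L^2}+\|F_1\|_{L^1(J;L^2)}+\|F_2\|_{L^2(J;L^{2_*})}.
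\end{equation*}
Moreover, the dyadic Littlewood--Paley projectors satisfy
\begin{equation*}
\|f\|_{L^{2^*}}^2\lesssim\sum_N\|P_Nf\|_{L^{2^*}}^2,\qquad\sum_N\|P_Nf\|^2_{L^{2_*}}\lesssim\|f\|_{L^{2_*}}^2.
\end{equation*}
\end{lemma}

We also use the decoupling theorem of Bourgain and Demeter \cite{BoDe15}.

\begin{lemma}\label{lem:BD}
Consider a smooth compact piece of hypersurface in $\R^{d+1}$ with definite second fundamental form, and a family of caps of radius $O(R^{-1})$ on it, with bounded overlap. Suppose that $\widehat{F_n}$ is supported in the $O(R^{-2})$-neighborhood of the $n$-th cap. Then for $2\le q\le\frac{2(d+2)}d$ and $\eta>0$,
\begin{equation*}
\Big\|\sum_nF_n\Big\|_{L^q}\le C_\eta R^\eta\Big(\sum_n\|F_n\|_{L^q}^2\Big)^{1/2}.
\end{equation*}
The constant is uniform over compact families of such hypersurfaces.
\end{lemma}

\subsection{The nonlinear flow}\label{sec:flow}
The damping term is the subdifferential of the continuous convex function $\frac bp\int|u|^p$ on the real Hilbert space $L^2(M)$. Its sum with the skew-adjoint operator $-\frac i2\Delta$ is therefore maximal monotone \cite{Br73}, and \eqref{eq:main} defines a semigroup $S_t$ of contractions of $L^2(M)$; see also \cite{CaGa11,BeDi22}. We have
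\begin{equation}\label{eq:G}
\|G\|_{L^2}\lesssim\|u\|_{L^2}^{1-\alpha},\qquad\|G\|_{L^{p'}}\le\|u\|_{L^p}^{p-1},
\end{equation}
with right hand sides equal to $1$ if $\alpha=1$. In particular $G\in L^\infty_{\rm loc}(\R_+;L^2)$. So Duhamel's formula and the $L^2$ energy identities hold for all solutions in the sense of Definition~\ref{def:sol}. This gives uniqueness, and
\begin{equation}\label{eq:mass}
\|u(t_2)\|_{L^2}^2+2b\int_{t_1}^{t_2}\|u(t)\|_{L^p}^pdt\le\|u(t_1)\|_{L^2}^2,\quad t_1\le t_2.
\end{equation}
Under the assumptions of Theorem~\ref{theo:full}, weak solutions to \eqref{eq:full} satisfy $\d_tu\in L^\infty(\R_+;H^{-1})$, so \eqref{eq:mass} holds for them too.

The following lemma combines Kato's use of the time derivative \cite{Ka87} with nonlinear interpolation \cite{Ta72}.

\begin{lemma}\label{lem:tail}
Let $0<s\le2$ and $u=S_tu_0$. There exists $C_1$, bounded when $\|u_0\|_{H^s}$ is bounded, such that
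\begin{equation}\label{eq:tail}
\|(1-\Pi_\ell)u(t)\|_{L^2}\le C_1\ell^s,\quad t\ge0,\ 0<\ell\le1.
\end{equation}
\end{lemma}

\begin{proof}
Let $f=\Pi_\ell u_0$, so that $\|u_0-f\|_{L^2}\lesssim\ell^s$ and $\|\Delta f\|_{L^2}\lesssim\ell^{s-2}$. By contraction, Duhamel's formula and \eqref{eq:G},
\begin{equation*}
\|S_{t+\tau}f-S_tf\|_{L^2}\le\|S_\tau f-f\|_{L^2}\lesssim\tau\ell^{s-2}.
\end{equation*}
The equation then gives $\|\Delta S_tf\|_{L^2}\lesssim\ell^{s-2}$, hence $\|(1-\Pi_\ell)S_tf\|_{L^2}\lesssim\ell^s$. Finally, $\|u(t)-S_tf\|_{L^2}\lesssim\ell^s$ by contraction.
\end{proof}

\begin{lemma}\label{lem:compare}
Let $u_0,v_0\in L^2(M)$ and $v(t)=U(t)v_0$. Then
\begin{equation*}
\|S_t(u_0+v_0)-S_tu_0-v(t)\|_{L^2}^2\le C(\alpha,b)\int_0^t\|v(t')\|_{L^p}^pdt'.
\end{equation*}
\end{lemma}

\begin{proof}
Let $u_1=S_t(u_0+v_0)$ and $u_2=S_tu_0$, with damping terms $G_1,G_2$. The time derivative of the left hand side is $2b\int_Me$, where
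\begin{equation*}
e=\RE\big((G_1-G_2)\overline{(v-u_1+u_2)}\big).
\end{equation*}
If $\alpha=1$, monotonicity gives $e\le2|v|$. If $\alpha<1$, we use the elementary bounds
\begin{equation*}
|G_1-G_2|\le\frac{C|u_1-u_2|}{(|u_1|+|u_2|)^{\alpha}},\qquad\RE\big((G_1-G_2)\overline{(u_1-u_2)}\big)\ge\frac{c|u_1-u_2|^2}{(|u_1|+|u_2|)^{\alpha}}.
\end{equation*}
They give $e\le|G_1-G_2|(|v|-c'|u_1-u_2|)$. This is nonpositive unless $|u_1-u_2|\le|v|/c'$, in which case $|G_1-G_2|\lesssim|v|^{1-\alpha}$. So $e\lesssim|v|^p$.
\end{proof}

\section{A non-concentration estimate}\label{sec:nonconc}

In this section the metric is arbitrary. We prove a version of the first part of Theorem~\ref{theo:linear} which allows source terms. Set
\begin{equation*}
q=\min\Big(p',\frac{2(d+2)}d\Big)\in(2,\infty),\qquad\nu=1-\frac2q=\frac2{q'}-1 .
\end{equation*}

\begin{proposition}\label{prop:key}
Let $0<\delta\le\frac1{d+10}$, and set
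\begin{equation}\label{eq:eps}
\eps=\frac{(2-q')\,\delta\alpha^2}{100},\qquad\Lambda=h^{\frac d4-\eps}.
\end{equation}
If $h>0$ is small enough, there is no interval $I$ with $h^{1/2}\le|I|<\infty$, and no $w\in C(I;L^2)$, with all of the following properties.
\begin{itemize}
\item[(a)] For $t\in I$, $w(t)\in E_{1/h}$ and $\frac14\le\|w(t)\|_{L^2}\le1$.
\item[(b)] We have $\d_tw-\frac i2\Delta w=F+H$ with $F,H\in L^1(I;L^2)$, and for some function $n$,
\begin{equation*}
\|w(t)\|_{L^p}\le n(t),\quad\|F(t)\|_{L^{p'}}\le h^{-\delta}\Lambda^{-\alpha}n(t)^{p-1},\quad\int_In^p\le\Lambda^\alpha|I|.
\end{equation*}
\item[(c)] For all intervals $J\subset I$ with $|J|\le h^{1-\delta}$, $\big\|\int_JU(-t)H(t)dt\big\|_{L^2}\le h^\delta$.
\item[(d)] For $0\le\tau\le h$, $\int_{I\cap(I-\tau)}\|w(t+\tau)-U(\tau)w(t)\|_{L^2}^2dt\le10^{-3}|I|$.
\end{itemize}
\end{proposition}

The first part of Theorem~\ref{theo:linear} is the case $\alpha=1$, $h=1/k$, $I=[0,1]$, $F=H=0$.

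\subsection{Extraction of a wave packet}
Let $J_0=[\tau_0/2,\tau_0]$. Multiply $\mathfrak a_h$ by a cutoff in $\tau$, equal to $1$ on $J_0$ and supported in $(\tau_0/4,2\tau_0)$. Let $\mathcal E$ be the operator, from functions of $y$ to functions of $(\tau,x)$, whose kernel is the main term in \eqref{eq:kernel}. Let $(\chi_j)$ be a partition of unity on $M$, subordinate to balls of radius $\sqrt h$ with bounded overlap, whose derivatives of order $n$ are $O(h^{-n/2})$.

The next lemma is a variable coefficient decoupling inequality. Such inequalities, and the method of proof, are due to Beltran, Hickman and Sogge \cite{BHS}; see also \cite{ILX,Sc21}. We include the argument because our amplitude depends on $h$.

\begin{lemma}\label{lem:dec}
If $\tau_0$ is small enough, then for $\eta>0$ and $\|f\|_{L^2}\le1$,
\begin{equation*}
\|\mathcal Ef\|_{L^q}\le C_\eta h^{-\eta}\Big(\sum_j\|\mathcal E(\chi_jf)\|_{L^q}^2\Big)^{1/2}+O(h^\infty).
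\end{equation*}
\end{lemma}

\begin{proof}
We work in a chart for $y$. Let $R\approx h^{-\eta}$ be an integer, and group the indices $j$ according to nested cubes of sides $R^{-1},R^{-2},\dots$ It suffices to decouple a group of size $\theta$ into its subgroups of size $\theta/R$, with a loss $C_\eta R^\eta$, when $R^3\sqrt h\le\theta\le R^{-1}$. Indeed there are at most $1/\eta$ such steps, and the remaining scales cost $R^C$ by the Cauchy--Schwarz inequality. The total loss is $O(h^{-C\eta})$.

Let $y_0$ be the center of the group. We use $\xi=\nabla_y\varphi(\tau,x,y_0)$ as a variable in place of $x$, and write
\begin{equation*}
\varphi(\tau,x,y_0+\theta z)=\varphi(\tau,x,y_0)+\theta\,\xi\cdot z+\theta^2\Phi_\theta(\tau,\xi,z),
\end{equation*}
where $\Phi_\theta$ is smooth in all variables, up to $\theta=0$. The first term gives a unimodular factor, which we discard. The Hessian of $\frac12\dist(x,\cdot)^2$ at $y_0$ differs from the metric by a smooth function of $\tau\xi$ vanishing to second order at the origin. Hence
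\begin{equation*}
\d_\tau\Phi_0=-\frac{|z|_{y_0}^2}{2\tau^2}+O(|z|^2),
\end{equation*}
which is a definite quadratic form if $\tau_0$ is small.

Take smooth cutoffs $\zeta_B$, with $\sum_B\zeta_B^q=1$, adapted to the boxes
\begin{equation*}
\tau=\tau_B+h\theta^{-2}X_0,\quad\xi=\xi_B+h\theta^{-1}X',\quad|X|\lesssim R^3.
\end{equation*}
Since $h\theta^{-2}\le R^{-6}$, the $X$-derivatives of order $n\ge2$ of the phase $h^{-1}(\theta\xi\cdot z+\theta^2\Phi_\theta)$ are $O(R^{-3n})$. So on each box, the kernel is the product of a function smooth at scale $R^3$ and of a plane wave in $X$ of frequency
\begin{equation*}
\big(\d_\tau\Phi_\theta,\ z+\theta\nabla_\xi\Phi_\theta\big)(\tau_B,\xi_B,z).
\end{equation*}
As $z$ varies, this point describes a hypersurface which is $C^\infty$-close to the graph of $\d_\tau\Phi_0$. Up to errors $O(h^\infty)$, the contribution of each subgroup thus has its Fourier support in the $R^{-2}$-neighborhood of a cap of radius $O(R^{-1})$. We apply Lemma~\ref{lem:BD} on each box, and sum over the boxes by Minkowski's inequality.
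\end{proof}

We have $\mathcal E(\chi_jf)(\tau,x)=h^{-d/4}(f\mid\psi_{j,\tau,x})$, where
\begin{equation}\label{eq:packet}
\psi_{j,\tau,x}(y)=h^{-d/4}\chi_j(y)\,\overline{\mathfrak a_h(\tau,x,y)}\,e^{-i\varphi(\tau,x,y)/h}.
\end{equation}
We call these functions \emph{packets}, and let $\mathcal W(f)$ be the supremum of $|(f\mid\psi)|$ over all packets. The following statement is in the spirit of the refined Strichartz estimates of \cite{Bo98,BeVa07}.

\begin{lemma}\label{lem:inverse}
Suppose that $\|f\|_{L^2}\le1$, $\|f\|_{L^{q'}}\lesssim\Lambda^\nu$ and $\|\mathcal Ef\|_{L^q}\gtrsim\Lambda^{-\nu}$. Then $\mathcal W(f)>h^{6\eps/(2-q')}$ for $h$ small.
\end{lemma}

\begin{proof}
For fixed $\tau$, $\mathcal E$ is bounded on $L^2$, and has norm $O(h^{-d/2})$ from $L^1$ to $L^\infty$. By interpolation and by H\"older's inequality respectively,
\begin{equation*}
\|\mathcal E(\chi_jf)\|_{L^q}\lesssim h^{-\nu d/2}\|\chi_jf\|_{L^{q'}},\qquad\|\mathcal E(\chi_jf)\|_{L^q}\lesssim\big(h^{-d/4}\mathcal W(f)\big)^\nu .
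\end{equation*}
In Lemma~\ref{lem:dec}, we use the first bound to the power $q'$ and the second one to the power $2-q'$. With $\eta=\nu\eps$, we get
\begin{equation*}
\Lambda^{-\nu}\lesssim h^{-\nu\eps}\big(h^{-d/2}\Lambda\big)^{\nu q'/2}\big(h^{-d/4}\mathcal W(f)\big)^{\nu(1-q'/2)}.
\end{equation*}
The powers of $h^{d/4}$ cancel, so $\mathcal W(f)^{1-q'/2}\gtrsim h^{(2+q'/2)\eps}$. As $2+q'/2<3$, the lemma follows.
\end{proof}

\subsection{Spreading of a wave packet}
The width of a packet is governed by a complex Jacobi matrix. It grows at least linearly in the direction of motion. It may also grow exponentially in other directions, and then we can follow the packet only for a logarithmic time. The point of the next lemma is that the average spreading is a power of $K$ in all cases.

\begin{lemma}\label{lem:jacobi}
Let $\mathcal R(\tau)$ be a continuous family of real symmetric $d\times d$ matrices, with $\|\mathcal R\|\le C_0$ and $\mathcal Re_1=0$. Let $A$ solve
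\begin{equation*}
A''+\mathcal RA=0,\quad A(0)=\mathrm{Id},\quad A'(0)=i\,\mathrm{Id}.
\end{equation*}
For $K$ large, let $\tau_*$ be the first time at which $\|A\|=K$. Then $1\le\tau_*\le K$, $\|A'\|\lesssim K$ on $[0,\tau_*]$, and
\begin{equation}\label{eq:avdet}
\frac1{\tau_*}\int_0^{\tau_*}|\det A|^{\alpha/2}d\tau\gtrsim K^{\alpha^2/6}.
\end{equation}
The constants depend only on $C_0$ and $d$.
\end{lemma}

\begin{proof}
We have $Ae_1=(1+i\tau)e_1$, so $\|A(\tau)\|\ge\tau$ and $\tau_*\le K$. Gronwall's lemma gives $\tau_*\ge1$ for $K$ large. On $[0,\tau_*]$, $A$ and $A''$ are $O(K)$, hence so is $A'$.

The identities $A^TA'=A'^TA$ and $A^*A'-A'^*A=2i\,\mathrm{Id}$ show that $A$ is invertible, that $\Gamma=A'A^{-1}$ is symmetric, and that $\IM\Gamma=(AA^*)^{-1}$. Therefore $\|(\Gamma+i)^{-1}\|\le1$, and the spectrum of $\Gamma+i$ lies in the upper half-plane. Since $\Gamma'=-\Gamma^2-\mathcal R$, the principal logarithm satisfies
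\begin{equation*}
\frac d{d\tau}\tr\log(\Gamma+i)=-\tr(\Gamma-i)+\tr\big((\Gamma+i)^{-1}(1-\mathcal R)\big)=-\tr\Gamma+O(1).
\end{equation*}
The imaginary part of $\tr\log(\Gamma+i)$ stays in $(0,d\pi)$. So for every interval $J$,
\begin{equation*}
\int_J\|A^{-1}\|^2\le\int_J\tr\IM\Gamma\lesssim1+|J|.
\end{equation*}
If $|J|\gtrsim1$, it follows that $\|A^{-1}\|\lesssim1$, and thus $|\det A|\gtrsim\|A\|$, on at least half of $J$. We apply this to $[\tau_*/2,\tau_*]$, where $\|A\|\ge\tau_*/2$, and to $[\tau_*-c,\tau_*]$, where $\|A\|\ge K/2$ if $c$ is a small constant. With $\gamma=\alpha/2$, the left hand side of \eqref{eq:avdet} is at least a constant times
\begin{equation*}
\max\big(\tau_*^\gamma,K^\gamma/\tau_*\big)\ge K^{\gamma^2/(1+\gamma)}\ge K^{\alpha^2/6}.\qedhere
\end{equation*}
\end{proof}

We now use the classical approximation of wave packets by the quadratic part of the Hamiltonian \cite{Ha80,CoRo97}, keeping track of the dependence on $K$.

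\begin{lemma}\label{lem:beam}
Let $\psi$ be a packet, and $K$ be large. There exist $A$ and $\tau_*$ as in Lemma~\ref{lem:jacobi}, and a smooth function $\phi$ on $[0,h\tau_*]\times M$ with $\phi(0)=\psi$, such that
\begin{align}
&\int_0^{h\tau_*}\Big\|\d_t\phi-\frac i2\Delta\phi\Big\|_{L^2}dt\lesssim h^{1/2}K^4,\label{eq:beamerror}\\
&\|\phi(h\tau)\|_{L^r}\lesssim\big(h^{d/2}|\det A(\tau)|\big)^{\frac1r-\frac12},\quad1\le r\le\infty.\label{eq:beamnorm}
\end{align}
The constants do not depend on $h$, $K$ or $\psi$.
\end{lemma}

\begin{proof}
Let $y_0$ be the center of the ball which supports $\psi$. Write the gradient at $y_0$ of the phase $-\varphi$ in \eqref{eq:packet} as $\varrho e_1$, with $|e_1|=1$ and $0\le\varrho\le C$. Take Fermi coordinates $x=(x_1,x')$ along the whole unit speed geodesic issued from $(y_0,e_1)$. Since $M$ is compact, they are coordinates on each ball of a fixed small radius centered on the axis, and the metric has uniformly bounded derivatives there. We have
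\begin{equation*}
g^{jk}=\delta^{jk}+O(|x'|^2),\qquad g^{11}=1+\mathcal R_0(x_1)x\cdot x+O(|x'|^3),
\end{equation*}
where $\mathcal R_0$ is real symmetric and $\mathcal R_0e_1=0$. The first order coefficients of $\Delta$ are $O(|x'|)$. In these coordinates, $\psi=h^{-d/4}e^{i\varrho x_1/h}\Psi_0(x/\sqrt h)$, with $\Psi_0$ in a fixed bounded subset of $C_c^\infty(\R^d)$.

Let $\mathcal R(\tau)=\varrho^2\mathcal R_0(\varrho\tau)$, which defines $A$ and $\tau_*$. Solve
\begin{equation*}
i\d_\tau\Psi+\frac12\Delta_Y\Psi=\frac12(\mathcal R(\tau)Y\cdot Y)\Psi,\quad\Psi(0)=\Psi_0 .
\end{equation*}
With $\chi_0$ a fixed cutoff of small support, equal to $1$ near the origin, set
\begin{equation*}
\phi(h\tau,x)=h^{-d/4}\chi_0(x-\varrho\tau e_1)\,e^{i(\varrho x_1-\varrho^2\tau/2)/h}\,\Psi(\tau,Y),\qquad Y=\frac{x-\varrho\tau e_1}{\sqrt h}.
\end{equation*}
When we apply $i\d_\tau+\frac h2\Delta$ to this function, the terms of order $h^{-1}$, $h^{-1/2}$ and $1$ cancel. Taylor's formula, together with $\sqrt h|Y|\lesssim1$ on the support of $\phi$, bounds the rest in $L^2$ by
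\begin{equation}\label{eq:sigma3}
Ch^{1/2}\sum_{|\beta|+|\gamma|\le3}\|Y^\beta\d_Y^\gamma\Psi(\tau)\|_{L^2}.
\end{equation}
The Hamiltonian being quadratic, the Heisenberg evolution of $(Y,-i\nabla_Y)$ is linear, with coefficients given by the real and imaginary parts of $A$ and $A'$. So \eqref{eq:sigma3} is $O(h^{1/2}K^3)$ on $[0,\tau_*]$, and \eqref{eq:beamerror} follows since $\tau_*\le K$.

The solution with datum $e^{-|Y|^2/2}$ has modulus $|\det A|^{-1/2}e^{-(AA^*)^{-1}Y\cdot Y/2}$. Its $L^r$ norm is a constant times $|\det A|^{1/r-1/2}$. Phase space translates of this datum evolve into phase space translates of this solution, and $\Psi_0$ is an integral of such translates against a density which is bounded in $L^1(\R^{2d})$. This proves \eqref{eq:beamnorm}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:key}}
Suppose that $I$ and $w$ exist. By (b) and the one-sided maximal inequality, and by (d) and Chebyshev's inequality, there is a time in the first half of $I$, which we take as the origin, such that $f=w(0)$ satisfies
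\begin{gather}
\frac1t\int_0^tn^p\le10\Lambda^\alpha,\quad0<t\le|I|/2,\label{eq:good1}\\
\frac1{|J_0|}\int_{J_0}\|w(h\tau)-U(h\tau)f\|_{L^2}^2d\tau\le\frac1{64}.\label{eq:good2}
\end{gather}
Since $p\le q'<2$ and $\|w\|_{L^2}\le1$, we have $\|w\|_{L^{q'}}^{q'}\le(n^p)^{(2-q')/\alpha}$. By \eqref{eq:good1}, Jensen's inequality and the continuity of $w$,
\begin{equation*}
\|f\|_{L^{q'}}+\|w(h\,\cdot)\|_{L^{q'}(J_0\times M)}\lesssim\Lambda^\nu.
\end{equation*}
By (a) and \eqref{eq:good2}, the average of $\RE(w(h\tau)\mid U(h\tau)f)$ over $J_0$ is at least $\frac1{16}-\frac1{128}$. As $\Pi_{h/2}f=f$, H\"older's inequality gives $\|\mathcal Ef\|_{L^q}\gtrsim\Lambda^{-\nu}$. Lemma~\ref{lem:inverse} provides a packet $\psi$ with
\begin{equation*}
|(f\mid\psi)|\ge h^{6\eps/(2-q')}=h^{6\delta\alpha^2/100}.
\end{equation*}

Let $K=h^{-\delta}$, and let $\phi$ be given by Lemma~\ref{lem:beam}. Note that $h\tau_*\le h^{1-\delta}\le|I|/2$. The function $\tilde w(t)=w(t)-\int_0^tU(t-t')H(t')dt'$ solves $\d_t\tilde w-\frac i2\Delta\tilde w=F$, and $\|\tilde w-w\|_{L^2}\le h^\delta$ on $[0,h\tau_*]$ by (c). Differentiating $(\tilde w\mid\phi)$, we get, for $0\le t\le h\tau_*$,
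\begin{equation*}
|(w(t)\mid\phi(t))-(f\mid\psi)|\lesssim h^\delta+h^{1/2}K^4+\int_0^{h\tau_*}\|F\|_{L^{p'}}\|\phi\|_{L^p}dt'.
\end{equation*}
By (b), \eqref{eq:good1} and \eqref{eq:beamnorm}, the last term is at most a constant times
\begin{equation*}
hK\cdot h^{-\delta}\Lambda^{-\alpha/p}\cdot\big(h^{d/4}K^{d/2}\big)^{\alpha/p}\le h^{1-\delta(2+d/2)}\le h^{1/2}.
\end{equation*}
The total error is $O(h^\delta)$, so $|(w(t)\mid\phi(t))|\ge\frac12h^{6\delta\alpha^2/100}$ on $[0,h\tau_*]$. H\"older's inequality and \eqref{eq:beamnorm} with $r=p'$ then give
\begin{equation*}
n(h\tau)^p\gtrsim h^{12\delta\alpha^2/100}\,h^{\alpha d/4}\,|\det A(\tau)|^{\alpha/2}.
\end{equation*}
Averaging over $[0,\tau_*]$, and using \eqref{eq:good1} and \eqref{eq:avdet}, we obtain
\begin{equation*}
h^{-\alpha\eps}\gtrsim h^{12\delta\alpha^2/100}\,h^{-\delta\alpha^2/6}.
\end{equation*}
This is false for small $h$, because $\alpha\eps\le\delta\alpha^2/100$ and $\frac{13}{100}<\frac16$. \qed

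\section{Finite time extinction up to the critical dimension}\label{sec:ext}

\subsection{Reduction to Proposition~\ref{prop:key}}\label{sec:reduc}
Let $u$ satisfy \eqref{eq:mass}, \eqref{eq:tail}, and
\begin{equation*}
\d_tu-\frac i2\Delta u=-bG-iWu,
\end{equation*}
where $W=0$ for \eqref{eq:main}, and $W=V+\lambda|u|^{2\si_1}-ia|u|^{2\si_2}$ for \eqref{eq:full}. We may assume $C_1\ge\|u(0)\|_{L^2}$. Suppose that $s>\frac d4-\eps$, where $\eps$ is given by \eqref{eq:eps} for some $\delta$ to be specified.

For $0<m\le\|u(0)\|_{L^2}$, let $I_m$ be the time interval on which $m/2\le\|u\|_{L^2}\le m$. Define $\ell$ by $C_1\ell^s=m/4$. On $I_m$, we have
\begin{equation*}
m/4\le\|\Pi_\ell u\|_{L^2}\lesssim\ell^{-d/2}\|u\|_{L^p}.
\end{equation*}
In view of \eqref{eq:mass}, $|I_m|$ is bounded in terms of $m$ and $C_1$. We will show that, for some $\eta>0$,
\begin{equation}\label{eq:halving}
|I_m|\le m^{\alpha\eta/2}\quad\text{for }m\text{ small enough}.
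\end{equation}
Summing over dyadic values of $m$ then gives extinction, at a time bounded in terms of $C_1$.

Suppose that \eqref{eq:halving} fails, and take $I\subset I_m$ with $|I|=m^{\alpha\eta/2}$. Define $h$ by
\begin{equation*}
\Lambda=h^{\frac d4-\eps}=m^{1-\eta}.
\end{equation*}
Since $s>\frac d4-\eps$, we can fix $\eta>0$ so small that, as $m\to0$,
\begin{equation}\label{eq:scales}
h=o(\ell|I|),\qquad h^{1/2}=o(|I|),\qquad m^{-\alpha\eta}=o(h^{-\delta}).
\end{equation}
With $C$ a bound for $\Pi_\ell$ on $L^p$, set
\begin{equation*}
w=\frac{\Pi_\ell u}m,\quad F=-\frac bm\Pi_\ell G,\quad H=-\frac im\Pi_\ell(Wu),\quad n=\frac Cm\|u\|_{L^p}.
\end{equation*}
Property (a) is clear. By \eqref{eq:mass} and \eqref{eq:G},
\begin{equation*}
\int_In^p\lesssim m^\alpha=m^{\alpha\eta/2}\Lambda^\alpha|I|,\qquad\|F\|_{L^{p'}}\lesssim m^{-\alpha}n^{p-1}=m^{-\alpha\eta}\Lambda^{-\alpha}n^{p-1},
\end{equation*}
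so (b) holds for small $m$. To reach a contradiction, it remains to check (c) and (d).

\subsection{First part of Theorem~\ref{theo:main}}
We take $\delta=\frac1{d+10}$. The bound \eqref{eq:tail} comes from Lemma~\ref{lem:tail}, and (c) holds since $H=0$.

Property (d) does not follow from the $L^2$ bound in \eqref{eq:G}: if $\alpha=1$ and $s>1$, this bound gives a relative error $h/m$, which may be large. We pair the damping with the solution instead, on the shorter time scale $\ell^2$. Let
\begin{equation*}
D_\si(t)=w(t+\si)-U(\si)w(t)=-\frac bm\int_t^{t+\si}U(t+\si-t')\Pi_\ell G(t')dt'.
\end{equation*}
For $0\le\si\le\ell^2$, the operators $U(\si)\Pi_\ell$ are uniformly bounded on $L^p$ and on $L^{p'}$, by Lemma~\ref{lem:BGT}. We estimate the first expression of $D_\si$ in $L^p$, and the second one in $L^{p'}$:
\begin{equation*}
\|D_\si(t)\|_{L^2}^2\lesssim\frac1{m^2}\big(\|u(t)\|_{L^p}+\|u(t+\si)\|_{L^p}\big)\int_t^{t+\si}\|u(t')\|_{L^p}^{p-1}dt'.
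\end{equation*}
Young's inequality and \eqref{eq:mass} give
\begin{equation*}
\int_{I\cap(I-\si)}\|D_\si(t)\|_{L^2}^2dt\lesssim\frac\si{m^2}\int_I\|u\|_{L^p}^pdt\lesssim\si .
\end{equation*}
For $0<\tau\le h$, write $\tau=N\si$ with $N=\lceil\tau/\ell^2\rceil$. Then $\|D_\tau(t)\|_{L^2}\le\sum_{j=0}^{N-1}\|D_\si(t+j\si)\|_{L^2}$, hence
\begin{equation*}
\int_{I\cap(I-\tau)}\|D_\tau(t)\|_{L^2}^2dt\lesssim N^2\si\le h+\frac{h^2}{\ell^2}=o(|I|),
\end{equation*}
by \eqref{eq:scales}. This proves (d), and the first part of Theorem~\ref{theo:main}.

\subsection{Proof of Theorem~\ref{theo:full}}
Now \eqref{eq:tail} holds with $s=1$, by the definition of weak solutions, so $\ell\approx m$. Since $d\le4$, we have $s>\frac d4-\eps$ for any $\delta$. We claim that there exists $\delta_1\in(0,1/4]$, depending only on $d,\si_1,\si_2$, such that
\begin{equation}\label{eq:H}
\Big\|\int_JU(-t)H(t)dt\Big\|_{L^2}\lesssim\ell^{\delta_1},\quad\text{for }J\subset I_m,\ |J|\le\ell .
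\end{equation}

\smallbreak\noindent{\bf Case $d\le2$.} The Gagliardo--Nirenberg inequality gives $\|Wu\|_{L^2}\lesssim\|u\|_{L^2}$, and \eqref{eq:H} follows.

\smallbreak\noindent{\bf Case $d=3,4$.} Since $(d-2)\si_j<2$, $W$ belongs to $L^\infty(\R_+;L^r)$ for some $r>d/2$. Write $W=W_1+W_2$ with $W_2=W\mathbf 1_{|W|>\ell^{-1/2}}$. Then $|W_1|\le\ell^{-1/2}$, and $\|W_2\|_{L^{d/2}}\lesssim\ell^{2\delta_1}$ for some $\delta_1\in(0,1/4]$. The functions $F_1=-bG-iW_1u$ and $F_2=-iW_2u$ satisfy
\begin{equation*}
\|F_1\|_{L^1(J;L^2)}\lesssim\ell,\qquad\|F_2\|_{L^2(J;L^{2_*})}\lesssim\ell^{2\delta_1}X,\qquad X:=\|u\|_{L^2(J;L^{2^*})}.
\end{equation*}
Note that $X$ is finite by Sobolev embedding. For each dyadic $N$, cut $J$ into $\lceil N\ell\rceil$ equal intervals, and apply the third point of Lemma~\ref{lem:BGT} to $P_Nu$ on each of them. We have $\|P_Nu\|_{L^2}\lesssim\min(\ell,1/N)$. Squaring and summing over the intervals and over $N$, we find
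\begin{equation*}
X^2\lesssim\sum_N(1+N\ell)\min(\ell,1/N)^2+\ell^2+\ell^{4\delta_1}X^2.
\end{equation*}
So $X\lesssim\ell|\log\ell|^{1/2}$ for small $\ell$. Using Lemma~\ref{lem:BGT} once more, the left hand side of \eqref{eq:H} is at most $C(\ell^{1/2}+\ell^{2\delta_1}X/m)$, and the claim is proved.

\smallbreak
Take $\delta=\delta_1/10$. Since $\frac d4-\eps\ge\frac18$, we have $m^8\le h\le\ell$. An interval of length at most $h^{1-\delta}$ is a union of $O(\ell^{-\delta})$ intervals of length at most $\ell$. So the norm in (c) is $O(\ell^{9\delta})$, which is less than $h^\delta$ for small $m$. Finally, for $\tau\le h$, \eqref{eq:G} and (c) give
\begin{equation*}
\|w(t+\tau)-U(\tau)w(t)\|_{L^2}\lesssim\frac hm+h^\delta=o(1),
\end{equation*}
which implies (d). Theorem~\ref{theo:full} is proved.

\section{Waves which do not disperse}\label{sec:waves}

In this section we prove the second part of Theorem~\ref{theo:linear}. We fix $d\ge2$, a small $\eta>0$, and an integer $N$ with $N\eta\ge2d+6$.

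\subsection{A family of metrics}
Let $Q_0\in C^\infty([-1,1])$ be even, positive away from $0$, equal to $y^4$ near $0$ and to $1$ near $\pm1$. Set $z(y)=\int_0^y\sqrt{Q_0}$ and $z_1=z(1)$. To a parameter
\begin{equation*}
l=(l_0,\dots,l_{2N})\in\mathcal P:=(2z_1,\infty)^{2N+1}
\end{equation*}
we associate points $0=y_0<y_1<\dots<y_{2N+1}=y_*$ and a function $Q$ on $[0,y_*]$, as follows. We have $Q(y)=Q_0(y-y_n)$ for $|y-y_n|\le1$ and $1\le n\le2N$, we have $Q=1$ elsewhere, and
\begin{equation*}
\int_{y_n}^{y_{n+1}}\sqrt Q=l_n,\quad0\le n\le2N.
\end{equation*}
Extend $Q$ as an even, $2y_*$-periodic function, and endow $(\R/2y_*\Z)\times\Sp^{d-1}$ with the metric
\begin{equation*}
g_l=(1+Q(y))\big(dy^2+g_{\Sp^{d-1}}\big).
\end{equation*}
This is a cylinder with identical necks, whose spacings are our parameters. The concentration of waves on one such degenerate neck was studied by Christianson and Wunsch \cite{ChWu13}.

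On $\Sp^{d-1}\subset\R^d$, write $x_1+ix_2=\varrho e^{i\phi}$. Let $k$ be a large integer, and set
\begin{equation}\label{eq:omega}
\om_j^2=(k+j)(k+j+d-2)-j^2=k(k+d-2)+(2k+d-2)j .
\end{equation}
The important point is that $\om_j^2$ is an affine function of $j$. Let $\beta=(1+Q)^{(d-2)/4}$. For integer $j$, separation of variables shows that $\beta^{-1}\psi(y)(\varrho e^{i\phi})^{k+j}$ is annihilated by $\Delta+\om_j^2$ if and only if
\begin{equation}\label{eq:ode}
\psi''+\Big(\om_j^2Q-j^2-\frac{\beta''}\beta\Big)\psi=0.
\end{equation}
We want to choose $l$ so that \eqref{eq:ode} has an approximate Neumann solution on $[0,y_*]$ for many values of $j$ at once. Set
\begin{equation*}
r=k^{-1/3},\quad L=k^{1/3-\eta},\quad L_1=k^{1/3-2\eta}.
\end{equation*}
In \eqref{eq:ode}, we regard $j=L\zeta$ as a real parameter, with $|\zeta|\le1$. Write $\om=\om_j$ and $\Omega=(\om^2-j^2)^{1/2}$. Since $L^2/k\to0$,
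\begin{equation}\label{eq:lin}
\om-\om_0-j\to0\quad\text{and}\quad\Omega-\om\to0\quad\text{in }C^\infty([-1,1]_\zeta),\text{ as }k\to\infty.
\end{equation}
Across an interval of length $y$ on which $Q=1$, the vector $X=(\psi,\psi'/\Omega)^T$ is multiplied by $R(\Omega y)$, where
\begin{equation*}
R(\theta)=\begin{pmatrix}\cos\theta&\sin\theta\\-\sin\theta&\cos\theta\end{pmatrix}.
\end{equation*}

\subsection{Crossing one neck}
\begin{lemma}\label{lem:neck}
For $c\in\R^2$, let $\psi$ solve \eqref{eq:ode} on $[-1,1]$, with $Q=Q_0$ and $(r\psi(0),r^2\psi'(0))=c$.\\
(1) We have $\psi(y)=\RE(\mathfrak a(y,\zeta)e^{ijz(y)})$, where $\mathfrak a$ is linear in $c$ and
\begin{equation*}
|\d_\zeta^\nu\mathfrak a|\le C_\nu|c|\,(r+|y|)^{-1},\quad\nu\ge0.
\end{equation*}
(2) We have $X(\pm1)=R(\pm\Omega z_1)C_k^\pm(\zeta)c$, where $C_k^\pm$ converge in $C^\infty([-1,1])$ to constant matrices $C^\pm\in SL_2(\R)$.\\
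(3) The matrix $B=C^+(C^-)^{-1}$ is not a rotation.
\end{lemma}

\begin{proof}
By symmetry we consider $y\ge0$. Write $\psi(y)=r^{-1}\Psi(y/r)$. Then $(\Psi(0),\Psi'(0))=c$ and $\Psi''+\mathcal Q\Psi=0$ for $0\le Y\le1/r$, where
\begin{equation*}
\mathcal Q=r^2\om^2Q_0(rY)-k^{-2\eta}\zeta^2-r^2\frac{\beta''}\beta(rY).
\end{equation*}
Since $r^6k^2=1$, $\mathcal Q\to Y^4$ locally uniformly, with all derivatives in $(Y,\zeta)$. In particular, (1) holds for $0\le Y\le Y_0$, for any fixed $Y_0$, with $\mathfrak a=\psi e^{-ijz}$.

Say that $f\in\mathcal S^\mu$ if $|\d_Y^{\nu_1}\d_\zeta^{\nu_2}f|\lesssim Y^{\mu-\nu_1}$ on $[Y_0,1/r]$ for all $\nu_1,\nu_2$, uniformly in $k$. For $Y_0$ large, $\mathcal Q\in\mathcal S^4$ and $\mathcal Q\gtrsim Y^4$. We use the Liouville--Green iteration (see \cite{Ol74})
\begin{equation*}
P_0^2=\mathcal Q,\qquad P_{n+1}^2=\mathcal Q+P_n^{1/2}\big(P_n^{-1/2}\big)''.
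\end{equation*}
By induction, increasing $Y_0$ if necessary, $P_n\in\mathcal S^2$, $P_n\gtrsim Y^2$ and $P_{n+1}^2-P_n^2\in\mathcal S^{-2-6n}$. Fix $n$, and set
\begin{equation*}
P=P_n,\quad\rho=P_{n+1}^2-P_n^2,\quad\Theta=\int_{Y_0}^YP,\quad E=P^{-1/2}e^{i\Theta}.
\end{equation*}
Then $E''+(\mathcal Q-\rho)E=0$. Writing $\Psi=\RE(\gamma E)$ and $\Psi'=\RE(\gamma E')$, we obtain
\begin{equation*}
\gamma'=\frac{i\rho}{2P}\big(\gamma+e^{-2i\Theta}\bar\gamma\big).
\end{equation*}
Since $\Theta\in\mathcal S^3$, the coefficients of this equation and their $\zeta$-derivatives of order at most $n$ are $O(Y^{-4})$. They converge locally uniformly to those associated with
\begin{equation}\label{eq:model}
\Psi''+Y^4\Psi=0,
\end{equation}
which do not depend on $\zeta$. By Gronwall's lemma and dominated convergence, $\gamma(Y,\cdot)$ is uniformly bounded in $C^n$, and $\gamma(1/r,\cdot)$ converges in $C^n$ to the value at infinity of the corresponding function for \eqref{eq:model}. Next, the derivative of $\Theta-\om z(rY)$ is $P-r\om\sqrt{Q_0(rY)}\in\mathcal S^{-2}$. So this function is uniformly bounded in $C^n_\zeta$, and its value at $Y=1/r$ converges in $C^n$ to a constant. Since $n$ is arbitrary, (1) follows from \eqref{eq:lin}.

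Near $Y=1/r$, $\mathcal Q=r^2\Omega^2$ is independent of $Y$, so $P=r\Omega$ exactly. Therefore
\begin{equation*}
\psi(1)-\frac i\Omega\psi'(1)=\Big(\frac k\Omega\Big)^{1/2}\gamma e^{i\Theta}\Big|_{Y=1/r}.
\end{equation*}
In this complex notation, $R(\theta)$ is the multiplication by $e^{i\theta}$. The convergence in (2) follows, and the conservation of the Wronskian gives $\det C_k^\pm=k/\Omega\to1$.

We also see that $|C^\pm c|$ is the limiting amplitude of the oscillations of $Y\Psi(Y)$ as $Y\to\pm\infty$, where $\Psi$ solves \eqref{eq:model} with data $c$. This equation has an even solution and an odd solution, given for $Y>0$ by the Bessel functions
\begin{equation*}
\sqrt Y\,J_{\mp1/6}(Y^3/3)=\frac{c_0}Y\Big(\cos\Big(\frac{Y^3}3-\frac\pi4\pm\frac\pi{12}\Big)+o(1)\Big),\quad c_0>0.
\end{equation*}
Their sum has amplitude $2c_0\cos\frac\pi{12}$ at $+\infty$, and $2c_0\sin\frac\pi{12}$ at $-\infty$. So $B$ is not an isometry.
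\end{proof}

With $B_k=C_k^+(C_k^-)^{-1}$, solutions to \eqref{eq:ode} on $[0,y_*]$ satisfy
\begin{equation}\label{eq:transfer}
X(y_*)=R(\Omega l_{2N})\,B_k\,R(\Omega l_{2N-1})\cdots B_k\,R(\Omega l_0)\,X(0).
\end{equation}

\subsection{Tuning the spacings}
For $\theta,\tau\in\R^{2N+1}$, set
\begin{equation*}
\mathcal T(\zeta,\theta)=R(\theta_{2N}+\tau_{2N}\zeta)\,B\,R(\theta_{2N-1}+\tau_{2N-1}\zeta)\cdots B\,R(\theta_0+\tau_0\zeta),
\end{equation*}
and denote by $\mathcal T_{21}$ its lower left entry.

\begin{lemma}\label{lem:jets}
There exist $\tau$ and $\theta^*$ such that the map $\theta\mapsto\big(\d_\zeta^\nu\mathcal T_{21}(0,\theta)\big)_{0\le\nu<N}$ vanishes at $\theta^*$, and is a submersion at that point.
\end{lemma}

\begin{proof}
By the singular value decomposition, and up to a translation in $\theta$, we may assume that $B=\mathrm{diag}(\mu,1/\mu)$ with $\mu>1$. Let $\mathcal J=R(\pi/2)=R'(0)$. Since $B\mathcal JB=\mathcal J$,
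\begin{equation*}
BR(\pi/2+t)B=\mathcal JB^{-1}R(t)B.
\end{equation*}
For $1\le n\le N$, take $\theta_{2n-1}=\pi/2+t_n$ and $\tau_{2n-1}=0$, and let $R_n=R(\pi/8+n\zeta)$. Choose the rotation of index $0$ equal to $R_1$, that of index $2n$ equal to $R_{n+1}R_n^{-1}\mathcal J^{-1}$ for $1\le n<N$, and that of index $2N$ equal to $R_N^{-1}\mathcal J^{-1}$. Then $\mathcal T$ is the ordered product of the matrices $R_n^{-1}B^{-1}R(t_n)BR_n$.

Let $\theta^*$ correspond to $t=0$, so that $\mathcal T(\zeta,\theta^*)=\mathrm{Id}$ for all $\zeta$. At this point, $\d_{\theta_{2N}}\mathcal T_{21}=-1$ and $\d_{t_n}\mathcal T=\mathcal JR_n^TB^2R_n$, whence
\begin{equation*}
\d_{t_n}\mathcal T_{21}=-|BR_ne_1|^2=-\frac{\mu^2+\mu^{-2}}2-\frac{\mu^2-\mu^{-2}}2\cos\Big(\frac\pi4+2n\zeta\Big).
\end{equation*}
The derivative of order $\nu$ of this cosine at $\zeta=0$ is $\pm(2n)^\nu/\sqrt2$, with a sign depending only on $\nu$. We conclude by the invertibility of Vandermonde matrices.
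\end{proof}

Let $\psi_j$ be the solution to \eqref{eq:ode} on $[0,y_*]$ with $\psi_j(0)=1$ and $\psi_j'(0)=0$.

\begin{proposition}\label{prop:tuned}
Let $l^0\in\mathcal P$, and let $D\ge1$ be an integer such that $Dl^0\in2\pi\Z^{2N+1}$. There exist parameters $l^k\to l^0$ such that for $k$ large, $l=l^k$, $j\in D\Z$ and $|j|\le L_1$,
\begin{equation}\label{eq:psi}
|\psi_j'(y_*)|\lesssim k^{1-N\eta},\qquad\|\psi_j\|_{L^2}^2\gtrsim\frac1r,\qquad\psi_j(y)=\RE\big(\mathfrak a(y,j/L)e^{ijZ(y)}\big).
\end{equation}
Here $Z$ is real-valued, and
\begin{equation}\label{eq:ampl}
|\d_\zeta^\nu\mathfrak a(y,\zeta)|\lesssim\Big(r+\min_{1\le n\le2N}|y-y_n|\Big)^{-1},\quad\nu\le2.
\end{equation}
\end{proposition}

\begin{proof}
Choose $\vartheta\in[0,2\pi)^{2N+1}$ such that $\om_0(l^0+\tau/L)+\vartheta\in2\pi\Z^{2N+1}$. For $\theta$ near $\theta^*$, consider
\begin{equation*}
l=l^0+\frac\tau L+\frac{\vartheta+\theta}{\om_0}.
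\end{equation*}
By \eqref{eq:lin}, we have, modulo $2\pi\Z^{2N+1}$,
\begin{equation*}
\Omega l-jl^0=\om_0l+j(l-l^0)+(\Omega-\om_0-j)l\equiv\theta+\tau\zeta+o(1),
\end{equation*}
where the remainder tends to zero in $C^\infty$ with respect to $(\zeta,\theta)$. Let $\mathcal T^k(\zeta,\theta)$ be the product in \eqref{eq:transfer}, with each angle $\Omega l_n$ replaced by $\Omega l_n-jl_n^0$. This replacement has no effect when $j\in D\Z$. By Lemma~\ref{lem:neck}, $\mathcal T^k\to\mathcal T$ in $C^\infty$.

Lemma~\ref{lem:jets} and the inverse function theorem give $\theta^k\to\theta^*$ such that $\mathcal T^k_{21}(\cdot,\theta^k)$ vanishes to order $N$ at $\zeta=0$. This defines $l^k$. For $j\in D\Z$ with $|j|\le L_1$, Taylor's formula yields
\begin{equation*}
|\psi_j'(y_*)|=\Omega\,|\mathcal T^k_{21}(j/L,\theta^k)|\lesssim k\,(L_1/L)^N=k^{1-N\eta}.
\end{equation*}

The partial products in $\mathcal T^k$, and their inverses, are bounded in $C^\infty_\zeta$. So for $j\in D\Z$, the vector $c$ of Lemma~\ref{lem:neck} at each neck satisfies $|c|\approx1$, and is the value at $\zeta=j/L$ of a function bounded in $C^\infty$. The representation of $\psi_j$ follows on each neck from the first point of Lemma~\ref{lem:neck}. On the flat interval after $y_n$, it follows from \eqref{eq:lin}, with $Z(y)=\int_{y_n}^y\sqrt Q$. Finally, $|c|\approx1$ gives $\int_{|y-y_1|\le r}\psi_j^2\approx1/r$.
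\end{proof}

\subsection{Second part of Theorem~\ref{theo:linear}}
Fix $\varsigma\in C_c^\infty((-z_1,z_1))$ with $\varsigma'(0)=1$. The function $\tilde\psi_j=\psi_j-\psi_j'(y_*)\varsigma(\cdot-y_*)$ satisfies Neumann conditions on $[0,y_*]$, so its even periodic extension is in $H^2$. For any $l\in\mathcal P$ and any integer $D\ge1$, define
\begin{equation*}
v_j=\chi\Big(\frac j{L_1}\Big)\frac{\tilde\psi_j(y)}{\beta(y)}\,\chi(1-\varrho)\,(\varrho e^{i\phi})^{k+j},\qquad v(t)=\sum_{j\in D\Z}e^{-it\om_j^2/2}v_j .
\end{equation*}
By \eqref{eq:omega}, $v(t)$ is obtained from $v(0)$ by a rotation in $\phi$ and a constant phase factor. Its Lebesgue norms are thus independent of $t$. Let $\mathcal O_k$ be the set of all $l\in\mathcal P$ such that, for some $D$,
\begin{equation}\label{eq:Ok}
\|v\|_{L^1}<k^{-\frac d4+\frac16+2\eta}\|v\|_{L^2},\qquad\sum_{j\in D\Z}\|(\Delta+\om_j^2)v_j\|_{L^2}<k^{-d-1}\|v\|_{L^2}.
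\end{equation}
For fixed $k$ and $D$, these norms depend continuously on $l$, so $\mathcal O_k$ is open.

We claim that the parameter $l^k$ of Proposition~\ref{prop:tuned} belongs to $\mathcal O_k$ for $k$ large. Recall that $\int_{\Sp^{d-1}}\varrho^k\approx k^{-(d-2)/2}$. By orthogonality in $\phi$ and \eqref{eq:psi},
\begin{equation}\label{eq:vL2}
\|v\|_{L^2}^2\gtrsim\frac{L_1}r\,k^{-\frac{d-2}2}=k^{\frac23-2\eta-\frac{d-2}2}.
\end{equation}
The cutoff $\chi(1-\varrho)$ produces exponentially small errors, and the correction at $y_*$ contributes $O(k^{4-N\eta})=O(k^{-2d-2})$ to the sum in \eqref{eq:Ok}. This proves the second inequality in \eqref{eq:Ok}.

For the first one, we may replace $\tilde\psi_j$ by $\psi_j$. Fix $y$ and $\varrho$. By \eqref{eq:psi}, $v(0)$ is then the sum of two terms of the form
\begin{equation*}
\sum_{j\in D\Z}\mathfrak b(j/L_1)\,e^{ij(\phi\pm Z(y))}e^{ik\phi},
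\end{equation*}
where $\mathfrak b$ is supported in $(-1,1)$. By \eqref{eq:ampl}, and since $L_1=o(k)$,
\begin{equation*}
\|\mathfrak b\|_{C^2}\lesssim\varrho^{k/2}\Big(r+\min_n|y-y_n|\Big)^{-1}.
\end{equation*}
After two summations by parts, such a sum is bounded by
\begin{equation*}
C\|\mathfrak b\|_{C^2}L_1\Big(1+L_1\dist\big(\phi\pm Z(y),\tfrac{2\pi}D\Z\big)\Big)^{-2},
\end{equation*}
whose integral in $\phi$ is $O(\|\mathfrak b\|_{C^2})$. Hence $\|v\|_{L^1}\lesssim k^{-(d-2)/2}\log k$. With \eqref{eq:vL2}, we get
\begin{equation*}
\frac{\|v\|_{L^1}}{\|v\|_{L^2}}\lesssim k^{-\frac{d-2}4-\frac13+\eta}\log k=k^{-\frac d4+\frac16+\eta}\log k,
\end{equation*}
and the claim is proved.

The points $l^0$ allowed in Proposition~\ref{prop:tuned} are dense in $\mathcal P$. So $\bigcup_{k\ge k_0}\mathcal O_k$ is open and dense for every large $k_0$. By Baire's theorem, there exists $l$ which belongs to $\mathcal O_k$ for infinitely many $k$. We fix such an $l$.

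If $d=2$, the manifold we have constructed is $\T^2$. If $d\ge3$, all the functions $v_j$ are supported in a fixed compact subset of $\{\varrho>0\}$. This open set is diffeomorphic to the product of $\T^2$ and a ball of $\R^{d-2}$, so it embeds in $\R^d$, hence in $M$. We choose on $M$ any metric which coincides with $g_l$ near that compact set. Then \eqref{eq:Ok} holds on $M$.

Normalize $v$ in $L^2$, and let $f_k$ be the projection of $v(0)$ on $E_{2k}$. Since $4k^2-\om_j^2\ge1$, \eqref{eq:Ok} and Duhamel's formula give
\begin{equation*}
\|f_k-v(0)\|_{L^2}\le k^{-d-1},\qquad\|U(t)v(0)-v(t)\|_{L^2}\le k^{-d}\quad\text{for }|t|\le k.
\end{equation*}
Thus $\|U(t)f_k\|_{L^1}\lesssim k^{-\frac d4+\frac16+2\eta}$ for $|t|\le k$. After normalizing $f_k$, we obtain the second part of Theorem~\ref{theo:linear} with $3\eta$ in place of $\eta$, which is enough.

\section{Failure of extinction above the critical dimension}\label{sec:fail}

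We finally prove the second part of Theorem~\ref{theo:main}. Choose $\eta\in(0,1)$ with $s+4\eta\le\frac d4-\frac16$, and take the metric and the functions $f_k$ given by the second part of Theorem~\ref{theo:linear}. Set
\begin{equation*}
m_k=k^{-s-\eta},\qquad t_k=k^{\alpha\eta},\qquad v_k(t)=m_kU(t)f_k .
\end{equation*}
Since $f_k\in E_{2k}$, $v_k(0)\to0$ in $H^s$. For $0\le t\le t_k$, we have $\|v_k(t)\|_{L^1}\le m_kk^{-s-3\eta}=m_k^2k^{-2\eta}$. H\"older's inequality gives
\begin{equation*}
\int_0^{t_k}\|v_k\|_{L^p}^pdt\le\int_0^{t_k}\|v_k\|_{L^1}^\alpha\|v_k\|_{L^2}^{2-2\alpha}dt\le m_k^2k^{-\alpha\eta}.
\end{equation*}
By Lemma~\ref{lem:compare}, for $k$ large and every $u_0\in L^2(M)$,
\begin{equation}\label{eq:sep}
\|S_{t_k}(u_0+v_k(0))-S_{t_k}u_0\|_{L^2}\ge\frac{m_k}2 .
\end{equation}

Fix $\kappa>\frac{s+\eta}{\alpha\eta}$, so that $m_kt_k^\kappa\to\infty$. The sets
\begin{equation*}
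\mathcal F_n=\big\{u_0\in H^s(M):\ \|S_tu_0\|_{L^2}\le nt^{-\kappa}\text{ for all }t\ge1\big\}
\end{equation*}
are closed, because $S_t$ is continuous on $L^2$. If $u_0\in\mathcal F_n$, then \eqref{eq:sep} shows that $u_0+v_k(0)\notin\mathcal F_n$ for $k$ large. So $\mathcal F_n$ has empty interior. By Baire's theorem, the complement of $\bigcup_n\mathcal F_n$ is a dense $G_\delta$ subset of $H^s(M)$, and for $u_0$ in this set, $\limsup_{t\to\infty}t^\kappa\|S_tu_0\|_{L^2}=\infty$. This completes the proof of Theorem~\ref{theo:main}.

\end{document}
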